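\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title[Harnack Inequality and Sharp Gradient Estimates]
{Harnack Inequality and Sharp $C^{1,\sigma}$ Estimates for Fully Nonlinear Equations on Carnot Groups of Step Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the Harnack inequality and an interior $C^{1,\sigma}$ estimate for viscosity solutions of
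\[
F(D_H^2u)=f
\]
on the Heisenberg groups and on all other Carnot groups of step two. The operator $F$ is uniformly elliptic with an arbitrary ellipticity ratio and need not be concave. The range of exponents is optimal up to the endpoint: it is the Euclidean range in the horizontal dimension. We also show that entire solutions of the homogeneous equation with growth of order less than two are independent of the vertical variables. The proof replaces the Krylov--Safonov theory by a two-point maximum principle, in which the frames at the two points differ by a reflection or by a small rotation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the fully nonlinear subelliptic equation
\begin{equation}\label{eq:main}
F(D_H^2u)=f
\end{equation}
on a Carnot group $\G$ of step two. In exponential coordinates, $\G=\R^m\times\R^k$ with the product
\[
(x,t)(x',t')=\Bigl(x+x',\,t+t'+\tfrac12[x,x']\Bigr),
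\]
where $[\cdot,\cdot]:\R^m\times\R^m\to\R^k$ is a skew-symmetric bilinear map whose values span $\R^k$. The Heisenberg group $\mathbb H^n$ corresponds to $m=2n$, $k=1$ and the standard symplectic form. The left-invariant horizontal vector fields are $X_i=\partial_{x_i}+\frac12[x,e_i]\cdot\partial_t$, and
\[
\nabla_Hu=(X_iu)_{i=1}^m,\qquad
D_H^2u=\Bigl(\tfrac12(X_iX_j+X_jX_i)u\Bigr)_{i,j=1}^m .
\]
We write $d$ for the Carnot--Carath\'eodory distance and $B_r(p)$ for its open balls, with $B_r=B_r(0)$. Throughout, $F$ is a function on the symmetric $m\times m$ matrices such that, for some $0<\lambda\le\Lambda$,
\begin{equation}\label{eq:elliptic}
F(0)=0,\qquad
\lambda\tr P\le F(M+P)-F(M)\le\Lambda\tr P\quad\text{for all }M\text{ and all }P\ge0 .
\end{equation}
This class contains the Pucci operators and the Bellman and Isaacs operators of stochastic control and games. As an equation on $\R^{m+k}$, \eqref{eq:main} is degenerate at every point.

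For the Euclidean equation $F(D^2w)=0$ in the unit ball of $\R^m$, the theory of Krylov--Safonov \cite{KrylovSafonov} gives the Harnack inequality and, for some $\sigma>0$, the estimate
\begin{equation}\label{eq:euclid}
\|Dw\|_{C^\sigma(\{|x|<1/2\})}\le C(m,\lambda,\Lambda,\sigma)\sup_{|x|<1}|w| ;
\end{equation}
see \cite[Corollary~5.7]{CaffarelliCabre}. Let $\sigma_*=\sigma_*(m,\lambda,\Lambda)\in(0,1]$ be the supremum of the $\sigma\in(0,1)$ for which \eqref{eq:euclid} holds for all $F$ satisfying \eqref{eq:elliptic} and all viscosity solutions $w$.

It is a long-standing problem to extend these results to Carnot groups, even to $\mathbb H^1$. The Euclidean theory starts from the Alexandrov--Bakelman--Pucci estimate, whose proof uses the gradient map and does not carry over; see Danielli--Garofalo--Nhieu \cite{DanielliGarofaloNhieu}. Barriers can take its place when the operator is close to the sub-Laplacian. In this way Guti\'errez--Tournier \cite{GutierrezTournier} on $\mathbb H^1$, and Tralli \cite{TralliDensity} on groups of Heisenberg type, proved the Harnack inequality for linear equations in nondivergence form under a Cordes--Landis condition, that is, under a restriction on the size of $\Lambda/\lambda$. For \eqref{eq:main} this leaves the basic question:

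\medskip
\begin{quote}
\emph{Do solutions of \eqref{eq:main} satisfy the Harnack inequality and interior $C^{1,\sigma}$ estimates when the ratio $\Lambda/\lambda$ is arbitrary?}
\end{quote}
\medskip

\noindent We are not aware of an earlier interior estimate for any modulus of continuity in this generality, even for the Pucci equation on $\mathbb H^1$.

For $E\subset\G$, let
\[
\|v\|_{C^\sigma(E)}:=\sup_E|v|+\sup_{p,q\in E,\ p\ne q}\frac{|v(p)-v(q)|}{d(p,q)^\sigma}.
\]
The main theorem answers the question and identifies the best exponent.

\begin{theorem}\label{thm:main}
Let $\G$ be a Carnot group of step two, let $F$ satisfy \eqref{eq:elliptic}, and let $f\in C(B_1)$ be bounded. Let $u\in C(B_1)$ be a bounded viscosity solution of \eqref{eq:main} in $B_1$.
\begin{enumerate}
\item[(a)] If $u\ge0$, then
\[
\sup_{B_{1/2}}u\le C\Bigl(\inf_{B_{1/2}}u+\|f\|_{L^\infty(B_1)}\Bigr).
\]
\item[(b)] The horizontal gradient of $u$ exists, and for every $0<\sigma<\sigma_*$,
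\[
\|\nabla_Hu\|_{C^\sigma(B_{1/2})}\le C\bigl(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}\bigr).
\]
\end{enumerate}
The constants depend only on $\G$, $\lambda$, $\Lambda$ and, in \textup{(b)}, on $\sigma$.
\end{theorem}

Every Euclidean solution $w$ gives a solution $u(x,t)=w(x)$ on $\G$. Hence (b) fails for $\sigma_*<\sigma<1$, and the critical exponents of $\G$ and $\R^m$ are equal. By Nirenberg's theorem in the plane (see \cite{Nirenberg} and \cite[Chapter~4]{FernandezRealRosOton}), $\sigma_*=1$ when $m=2$. On $\mathbb H^1$, therefore, (b) holds for every $\sigma<1$.

The reason for the equality of the exponents is the following Liouville theorem.

\begin{theorem}\label{thm:liouville}
Let $\G$ and $F$ be as in Theorem~\ref{thm:main}, and let $u\in C(\G)$ be a viscosity solution of $F(D_H^2u)=0$ in $\G$. If $u$ is bounded below, then it is constant. If
\[
|u(p)|\le C\bigl(1+d(p,0)\bigr)^\kappa\qquad\text{for some }0\le\kappa<2,
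\]
then $u$ is independent of $t$. If moreover $\kappa<1+\sigma_*$, then $u$ is an affine function of $x$.
\end{theorem}

The bound $\kappa<2$ cannot be improved, because $u=t_1$ has quadratic growth and $D_H^2t_1=0$.

We now compare these statements with other work on subelliptic equations. For equations in divergence form, the Harnack inequality follows from Moser iteration; see Capogna--Danielli--Garofalo \cite{CapognaDanielliGarofalo}. Capogna \cite{Capogna} proved gradient regularity for quasilinear equations on $\mathbb H^n$ by first gaining regularity in the vertical direction. We proceed in the same order, but have no energy estimates. For linear equations in nondivergence form, regularity of the coefficients can replace the Cordes--Landis condition. Bramanti--Brandolini \cite{BramantiBrandolini} proved $L^p$ estimates for VMO coefficients, and Abedin--Guti\'errez--Tralli \cite{AbedinGutierrezTralli} proved the Harnack inequality on $\mathbb H^n$ for continuous symplectic coefficients. These results do not apply to \eqref{eq:main}, whose linearization has coefficients that depend on $D_H^2u$.

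In the fully nonlinear case, Cutr\`i--Tchou \cite{CutriTchou} constructed barriers for the Pucci operators on $\mathbb H^n$. Bardi--Goffi proved strong maximum principles \cite{BardiGoffiStrong} and Liouville theorems for subsolutions under conditions on the lower order terms \cite{BardiGoffiLiouville}. Ferrari--Vecchi \cite{FerrariVecchi} used doubling of variables on $\mathbb H^1$ to obtain H\"older continuity of bounded, uniformly continuous entire solutions of equations with a zeroth order term. Theorem~\ref{thm:main} is local and needs no such term. It does use that the same $F$ appears at every point, and we make no claim about linear equations with merely measurable coefficients.

A two-point argument also gives the recent Lipschitz estimate of Li--Wei \cite{LiWei} for the subcritical special Lagrangian equation, another nonconcave equation to which the Krylov--Safonov theory does not apply. They maximize a two-point function built from a concave modulus and a localizing term. At the maximum they move the two points along \emph{different} vectors, adapted to the equation, and complete a square in the difference of these vectors. Our argument has a similar outline. With $q^{-1}p=(\xi,\tau)$, the simplest form of our two-point function is
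\begin{equation}\label{eq:Z-intro}
Z(p,q)=u(p)-u(q)-L\Bigl[\bigl(|\xi|^3+|\tau|^2\bigr)^{\alpha/3}+\bigl(|\xi|^4+|\tau|^2\bigr)^{\gamma/2}\Bigr]-\beta\psi(p),
\end{equation}
where $\psi$ localizes, $\alpha<1$, and $\frac12<\gamma<\frac{2\alpha}3$.

If the displacement $(\xi,\tau)$ is mostly horizontal, the modulus in \eqref{eq:Z-intro} is concave in $|\xi|$, and two frames that differ by a reflection exclude a positive maximum. If it is mostly vertical, this concavity is lost. We then rotate one frame against the other by a small angle $\varepsilon$. The horizontal separation of the two points costs a term of order $\varepsilon^2$, while the commutator produces a term of order $\varepsilon$ whose sign we can choose. Completing the square gives a gain that exceeds the errors for every value of $\Lambda/\lambda$.

The modulus in \eqref{eq:Z-intro} is deliberately inhomogeneous. Since $\gamma>\frac12$, it gives more vertical regularity than a Lipschitz bound with respect to $d$ would. When $f=0$, an iteration raises $\gamma$ to any number below $1$. Blow-up limits therefore depend on $x$ alone, and \eqref{eq:euclid} applies to them.

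Two-point proofs of H\"older estimates for viscosity solutions originate with Ishii--Lions \cite{IshiiLions}; see \cite{HungLiuTrudinger} for a recent multi-point approach to second derivative estimates. They are the analytic counterpart of couplings of diffusions \cite{PorrettaPriola}. Brownian motion on $\mathbb H^1$ was coupled by Ben Arous--Cranston--Kendall \cite{BenArousCranstonKendall}. The idea of combining reflections with rotations is due to Kendall \cite{Kendall}, who used it to couple all L\'evy areas of a Brownian motion. Those works concern the sub-Laplacian. What is added here is a modulus for which the two moves work for every uniformly elliptic $F$ and give a vertical exponent above $\frac12$. We pass from the H\"older estimate to the Harnack inequality as in Luiro--Parviainen--Saksman \cite{LuiroParviainenSaksman}, and from the Liouville theorem to the gradient estimate by the blow-up argument of Serra \cite{Serra}.

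\medskip

\section{Proof of the main theorem}

Let $\delta_r(x,t)=(rx,r^2t)$ be the dilations of $\G$, and let $N(x,t)=(|x|^4+|t|^2)^{1/4}$. We use the following standard facts \cite{BonfiglioliLanconelliUguzzoni}. The distance $d$ is geodesic, left-invariant and homogeneous of degree one, and $d(p,q)$ is comparable to $N(q^{-1}p)$. Moreover $d((x,t),0)\ge|x|$, with equality when $t=0$. We call $\ell(x,t)=\ell_0+b\cdot x$ an \emph{affine function}; then
\begin{equation}\label{eq:affine}
\sup_{B_r}|\ell|=|\ell_0|+r|b| .
\end{equation}

For $p=(x,t)$ and $a\in\R^m$, put $S(p)a=(a,\frac12[x,a])\in\R^{m+k}$. The curve $s\mapsto p\,(sa,0)=p+sS(p)a$ is a straight line. Thus, for $v\in C^2$,
\begin{equation}\label{eq:hessian}
a^{\T}D_H^2v(p)\,a=\frac{d^2}{ds^2}\Big|_{s=0}v\bigl(p\,(sa,0)\bigr),
\qquad
D_H^2v(p)=S(p)^{\T}D^2v(p)S(p).
\end{equation}
Viscosity solutions are understood in the usual sense \cite{CrandallIshiiLions} for the equation $F(S^{\T}D^2u\,S)=f$ on $\R^{m+k}$. By \eqref{eq:hessian}, a function $u(x,t)=w(x)$ is a viscosity solution of $F(D_H^2u)=0$ exactly when $w$ is a viscosity solution of $F(D^2w)=0$.

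The class of equations is invariant under rescaling. If $u$ solves \eqref{eq:main}, $\ell$ is affine and $A,r>0$, then $v(p)=A^{-1}(u-\ell)(p_0\,\delta_rp)$ solves
\begin{equation}\label{eq:scaling}
\widetilde F(D_H^2v)=\frac{r^2}{A}f(p_0\,\delta_rp),
\qquad
\widetilde F(M)=\frac{r^2}{A}F\Bigl(\frac A{r^2}M\Bigr),
\end{equation}
and $\widetilde F$ satisfies \eqref{eq:elliptic} with the same $\lambda$ and $\Lambda$.

The first lemma records how ellipticity and the bracket condition enter the two-point argument.

\begin{lemma}\label{lem:algebra}
\textup{(i)} If $U,V\in\Sym(m)$ and $U-V\le hI$ with $h\ge0$, then
\[
F(U)-F(V)\le\lambda\tr(U-V)+m\Lambda h .
\]
\textup{(ii)} There is $c_0>0$ such that, for every unit vector $\omega\in\R^k$, some orthonormal pair $a_1,a_2\in\R^m$ satisfies $\omega\cdot[a_1,a_2]\ge c_0$.
\end{lemma}

\begin{proof}
Split $W=U-V$ into its positive and negative parts. By \eqref{eq:elliptic},
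\[
F(U)-F(V)\le\Lambda\tr W^+-\lambda\tr W^-=\lambda\tr W+(\Lambda-\lambda)\tr W^+,
\]
and $\tr W^+\le mh$. This gives (i).

Since the brackets span $\R^k$, the skew-symmetric form $\omega\cdot[\cdot,\cdot]$ is not zero. Its maximum over orthonormal pairs is therefore positive. This maximum is continuous in $\omega$, and (ii) follows by compactness.
\end{proof}

We call a triple $(\alpha,\mu,\gamma)$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
0<\alpha<1,\qquad 2<\mu\le3,\qquad \frac12<\gamma<\frac{2\alpha}{\mu},
\end{equation}
and we then set
\begin{equation}\label{eq:nu}
\nu:=2-\frac4\mu>0,\qquad \theta:=\max\Bigl\{0,\,1-\frac\nu\gamma\Bigr\}.
\end{equation}
For $g=(\xi,\tau)\in\G$, define
\begin{equation}\label{eq:phi}
\varrho(g):=\bigl(|\xi|^\mu+|\tau|^2\bigr)^{1/\mu},
\qquad
\varphi(g):=\varrho(g)^\alpha+N(g)^{2\gamma}.
\end{equation}
Since $\mu>2$, the function $\varphi$ is $C^2$ away from the origin. Since $2\gamma>\alpha$ and $2\alpha/\mu>\gamma$, on bounded sets we have
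\begin{equation}\label{eq:phi-size}
|\xi|^\alpha+|\tau|^\gamma\le\varphi(g)\le C\bigl(|\xi|^\alpha+|\tau|^\gamma\bigr).
\end{equation}

Suppose that $q^{-1}p=g\neq0$, and move the two points along $p\,(sa,0)$ and $q\,(sb,0)$, where $a,b\in\R^m$. Their relative position becomes
\[
g(s)=(-sb,0)\,g\,(sa,0)
=\Bigl(\xi+s(a-b),\ \tau+\frac s2[\xi,a+b]+\frac{s^2}2[a,b]\Bigr).
\]
Hence
\begin{equation}\label{eq:Q}
Q_g(a,b):=\frac{d^2}{ds^2}\Big|_{s=0}\varphi(g(s))
=z^{\T}D^2\varphi(g)\,z+D_\tau\varphi(g)\cdot[a,b],
\qquad
z=\Bigl(a-b,\tfrac12[\xi,a+b]\Bigr).
\end{equation}
The last term in $Q_g$ is the contribution of the commutator. We also put
\[
P(g):=\max\Bigl\{0,\ \max_{|a|=1}Q_g(a,a)\Bigr\}.
\]

\begin{lemma}\label{lem:frames}
Let $(\alpha,\mu,\gamma)$ be admissible and let $K>0$. There is $r_0>0$, depending only on $\G,\alpha,\mu,\gamma,K$, with the following property. If $0<N(g)<r_0$, then there are orthonormal bases $(a_i)$ and $(b_i)$ of $\R^m$ such that
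\begin{equation}\label{eq:frames}
\sum_{i=1}^mQ_g(a_i,b_i)+KP(g)\le-\varphi(g)^\theta .
\end{equation}
\end{lemma}

\begin{proof}
We assume $N=N(g)\le1$ and write $\varrho=\varrho(g)$. Constants depend only on $\G,\alpha,\mu,\gamma,K$, and $o(\cdot)$ refers to $g\to0$.

The function $\varrho^\alpha$ is homogeneous of degree $\alpha$ under $(\xi,\tau)\mapsto(s\xi,s^{\mu/2}\tau)$, and $N^{2\gamma}$ is homogeneous of degree $2\gamma$ under $\delta_s$. Thus, for $z=(z',z'')\in\R^m\times\R^k$,
\begin{equation}\label{eq:homogeneity}
\begin{aligned}
\bigl|z^{\T}D^2(\varrho^\alpha)z\bigr|&\le C\bigl(\varrho^{\alpha-2}|z'|^2+\varrho^{\alpha-\mu}|z''|^2\bigr),\\
\bigl|z^{\T}D^2(N^{2\gamma})z\bigr|&\le C\bigl(N^{2\gamma-2}|z'|^2+N^{2\gamma-4}|z''|^2\bigr).
\end{aligned}
\end{equation}
Set
\[
E:=|\xi|^2\bigl(\varrho^{\alpha-\mu}+N^{2\gamma-4}\bigr)\le\varrho^{\alpha+2-\mu}+N^{2\gamma-2}.
\]
We have $\varrho\le|\xi|+|\tau|^{2/\mu}\le2N$, $\alpha<2\gamma<2$ and $\mu<4$. It follows that
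\begin{equation}\label{eq:small}
N^{2\gamma-2}=o(\varrho^{\alpha-2}),\qquad E=o(\varrho^{\alpha-2}).
\end{equation}
By \eqref{eq:Q}, \eqref{eq:homogeneity} and \eqref{eq:small}, all unit vectors $a,b$ satisfy
\begin{equation}\label{eq:Q-bound}
Q_g(a,b)\le C\varrho^{\alpha-2}|a-b|^2+CE+D_\tau\varphi\cdot[a,b].
\end{equation}
In particular, $P(g)\le CE$.

When $\tau=0$, the second derivative of $\varrho^\alpha$ in the direction $(\xi/|\xi|,0)$ equals $\alpha(\alpha-1)\varrho^{\alpha-2}$. By continuity and homogeneity, there is $\eta_0>0$ such that this derivative is at most $-c\varrho^{\alpha-2}$ whenever $|\tau|^2\le\eta_0|\xi|^\mu$.

\vspace{6pt}
\emph{Case 1: $|\tau|^2\le\eta_0|\xi|^\mu$.}
\vspace{6pt}

Here $\xi\ne0$. Complete $a_1=\xi/|\xi|$ to an orthonormal basis, and take $b_1=-a_1$ and $b_i=a_i$ for $i\ge2$. For the pair $(a_1,b_1)$ we have $z=(2a_1,0)$ and $[a_1,b_1]=0$ in \eqref{eq:Q}. Each of the other pairs contributes at most $P(g)$. By \eqref{eq:small}, for small $g$,
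\[
\sum_{i=1}^mQ_g(a_i,b_i)+KP(g)\le-4c\varrho^{\alpha-2}+CN^{2\gamma-2}+CE\le-c\varrho^{\alpha-2}.
\]
The right-hand side tends to $-\infty$, while $\varphi^\theta\le1$ for small $g$. This gives \eqref{eq:frames}.

\vspace{6pt}
\emph{Case 2: $|\tau|^2>\eta_0|\xi|^\mu$.}
\vspace{6pt}

Since $|\xi|^4\le|\xi|^\mu$, both $\varrho^\mu$ and $N^4$ lie between $|\tau|^2$ and $(1+\eta_0^{-1})|\tau|^2$. The last inequality in \eqref{eq:admissible} then gives
\begin{equation}\label{eq:ratio}
\zeta:=\frac{\varrho^\alpha}{|\tau|^\gamma}\le C|\tau|^{\frac{2\alpha}\mu-\gamma}=o(1).
\end{equation}
Consequently
\begin{equation}\label{eq:E-vertical}
\varphi\le C|\tau|^\gamma,\qquad E\le C\varrho^2|\tau|^{\gamma-2}.
\end{equation}
The vector
\[
D_\tau\varphi=\Bigl(\frac{2\alpha}\mu\varrho^{\alpha-\mu}+\gamma N^{2\gamma-4}\Bigr)\tau
\]
is a positive multiple of $\tau$, and $|D_\tau\varphi|\ge c|\tau|^{\gamma-1}$.

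Let $a_1,a_2$ be given by Lemma~\ref{lem:algebra}(ii) for $\omega=\tau/|\tau|$, and complete them to an orthonormal basis. For $0<\varepsilon\le1$, take
\[
b_1=\cos\varepsilon\,a_1-\sin\varepsilon\,a_2,\qquad
b_2=\sin\varepsilon\,a_1+\cos\varepsilon\,a_2,\qquad
b_i=a_i\quad(i\ge3).
\]
Then $|a_i-b_i|\le\varepsilon$ and
\[
[a_1,b_1]=[a_2,b_2]=-\sin\varepsilon\,[a_1,a_2].
\]
By \eqref{eq:Q-bound}, there are $c_1,C_1>0$ such that
\begin{equation}\label{eq:square}
\sum_{i=1}^mQ_g(a_i,b_i)+KP(g)\le C_1\varrho^{\alpha-2}\varepsilon^2-2c_1|\tau|^{\gamma-1}\varepsilon+CE .
\end{equation}
The right-hand side is smallest for
\[
\varepsilon=\frac{c_1}{C_1}|\tau|^{\gamma-1}\varrho^{2-\alpha}.
\]
This choice is allowed for small $g$, because $\varrho^{2-\alpha}\le C\varrho\le C|\tau|^{2/3}$ and $\gamma>\frac12$. With \eqref{eq:ratio} and \eqref{eq:E-vertical}, inequality \eqref{eq:square} becomes
\[
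\sum_{i=1}^mQ_g(a_i,b_i)+KP(g)
\le-\frac{c_1^2}{C_1}|\tau|^{2\gamma-2}\varrho^{2-\alpha}+CE
\le-\Bigl(\frac{c_1^2}{C_1\zeta}-C\Bigr)\varrho^2|\tau|^{\gamma-2}.
\]
Finally, $\varrho^2\ge|\tau|^{4/\mu}$ and $\gamma\theta\ge\gamma-\nu$, so
\[
\varrho^2|\tau|^{\gamma-2}\ge|\tau|^{\gamma-\nu}\ge|\tau|^{\gamma\theta}\ge c\,\varphi^\theta .
\]
Since $\zeta\to0$, we obtain \eqref{eq:frames} for small $g$.
\end{proof}

We prove the two-point estimate for $C^2$ solutions first. The passage to viscosity solutions affects only one inequality and is carried out afterwards.

\begin{proposition}\label{prop:two-point}
Let $(\alpha,\mu,\gamma)$ be admissible, and let $u\in C^2(B_1)$ solve \eqref{eq:main} with $|u|\le1$ and $|f|\le1$. For $p,q\in B_1$ write $q^{-1}p=(\xi,\tau)$. Assume that one of the following holds:
\begin{enumerate}
\item[(i)] $\gamma\le\nu$;
\item[(ii)] $f=0$, and there is $\gamma_0\in(0,\gamma]$ with $\gamma_0>\gamma-\nu$ such that
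\[
|u(p)-u(q)|\le|\xi|^\alpha+|\tau|^{\gamma_0}\qquad\text{for all }p,q\in B_1 .
\]
\end{enumerate}
Then
\begin{equation}\label{eq:two-point}
|u(p)-u(q)|\le C\bigl(|\xi|^\alpha+|\tau|^\gamma\bigr)\qquad\text{for all }p,q\in B_{1/2},
\end{equation}
where $C$ depends only on $\G,\lambda,\Lambda$ and the exponents.
\end{proposition}

\begin{proof}
In case (i) we have $\theta=0$, and we put $j=1$. In case (ii) we have $\gamma_0/\gamma>\theta$, and we fix an integer $j\ge1$ with
\begin{equation}\label{eq:j}
\frac{\gamma_0}\gamma\Bigl(1-\frac1{2j}\Bigr)\ge\theta .
\end{equation}
Let $p_0\in B_{1/2}$ and $\psi(p):=N(p_0^{-1}p)^{4j}$. This is a polynomial, and by left invariance and homogeneity,
\begin{equation}\label{eq:psi}
\|D_H^2\psi\|\le C\psi^{1-\frac1{2j}} .
\end{equation}
Fix $\beta>0$, independent of $p_0$, such that $\beta\psi(p)\ge2$ whenever $d(p,p_0)\ge\frac18$. On $\overline B_{3/4}\times\overline B_{3/4}$, define
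\begin{equation}\label{eq:Z}
Z(p,q):=u(p)-u(q)-L\varphi(q^{-1}p)-\beta\psi(p).
\end{equation}
We show that $Z\le0$ for a large $L$ that depends only on the quantities listed in the statement. Taking $p=p_0$ and using \eqref{eq:phi-size} then gives \eqref{eq:two-point}, since the right-hand side of \eqref{eq:two-point} is symmetric in $p$ and $q$.

Suppose that $Z$ has a positive maximum at $(p,q)$, and put $g=q^{-1}p$.

\vspace{6pt}
\emph{Step 1: The maximum is interior, and the localization error is small.}
\vspace{6pt}

From $Z(p,q)>0$ we get $g\ne0$ and
\begin{equation}\label{eq:positive}
L\varphi(g)+\beta\psi(p)<u(p)-u(q)\le2 .
\end{equation}
Thus $d(p,p_0)<\frac18$. Let $r_0$ be given by Lemma~\ref{lem:frames} for $K=m\Lambda/\lambda$. If $L$ is large, \eqref{eq:positive} also gives
\[
d(p,q)<\tfrac18,\qquad N(g)<r_0,\qquad \varphi(g)\le1 .
\]
In particular, $p$ and $q$ lie in the open ball $B_{3/4}$.

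We claim that
\begin{equation}\label{eq:errors}
\beta\|D_H^2\psi(p)\|\le C\varphi(g)^\theta,\qquad |f(p)-f(q)|\le2\varphi(g)^\theta,
\end{equation}
with $C$ independent of $L$. In case (i) this is clear, since $\theta=0$. In case (ii) we have $f=0$, and \eqref{eq:positive} and \eqref{eq:phi-size} give
\[
\beta\psi(p)\le|\xi|^\alpha+|\tau|^{\gamma_0}\le2\varphi(g)^{\gamma_0/\gamma}.
\]
Now \eqref{eq:errors} follows from \eqref{eq:psi} and \eqref{eq:j}.

\vspace{6pt}
\emph{Step 2: The second variation contradicts the equation.}
\vspace{6pt}

Let $U=D_H^2u(p)$ and $V=D_H^2u(q)$. From the equation we need only
\begin{equation}\label{eq:sub-super}
F(U)\ge f(p),\qquad F(V)\le f(q).
\end{equation}
For unit vectors $a,b\in\R^m$, the function $s\mapsto Z\bigl(p\,(sa,0),q\,(sb,0)\bigr)$ has a maximum at $s=0$. By \eqref{eq:hessian}, \eqref{eq:Q} and \eqref{eq:errors},
\begin{equation}\label{eq:joint}
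a^{\T}Ua-b^{\T}Vb\le LQ_g(a,b)+C_2\varphi(g)^\theta,
\end{equation}
where $C_2$ is independent of $L$.

The choice $a=b$ in \eqref{eq:joint} gives
\[
U-V\le\bigl(LP(g)+C_2\varphi(g)^\theta\bigr)I .
\]
Next we insert the pairs $(a_i,b_i)$ of Lemma~\ref{lem:frames} into \eqref{eq:joint} and sum over $i$. Since both bases are orthonormal,
\[
\tr(U-V)\le L\sum_{i=1}^mQ_g(a_i,b_i)+mC_2\varphi(g)^\theta .
\]
Lemma~\ref{lem:algebra}(i) and \eqref{eq:frames} therefore yield
\begin{align*}
F(U)-F(V)
&\le\lambda L\Bigl(\sum_{i=1}^mQ_g(a_i,b_i)+\frac{m\Lambda}\lambda P(g)\Bigr)+2m\Lambda C_2\varphi(g)^\theta\\
&\le(-\lambda L+2m\Lambda C_2)\,\varphi(g)^\theta .
\end{align*}
On the other hand, $F(U)-F(V)\ge-2\varphi(g)^\theta$ by \eqref{eq:sub-super} and \eqref{eq:errors}. Since $\varphi(g)>0$, the two bounds are incompatible once $\lambda L>2+2m\Lambda C_2$.
\end{proof}

\begin{remark}
The two terms of $\varphi$ have different roles. The term $\varrho^\alpha$ is concave in $|\xi|$ outside a thin cusp around $\{\xi=0\}$. Inside this cusp, $N^{2\gamma}$ supplies a large vertical derivative. There the ratio of the gain to the error is at least $c/\zeta$, which tends to infinity. For this reason no condition on $\Lambda/\lambda$ appears.
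\end{remark}

Two known results are needed for the rest of the proof. The first is the theorem of sums, in which the semijets are the Euclidean ones.

\begin{lemma}[{\cite[Theorem~3.2]{CrandallIshiiLions}}]\label{lem:sums}
Let $u$ be continuous on an open set $\Omega\subset\R^n$. Suppose that $u(p)-u(q)-\Phi(p,q)$ has a local maximum at a point $(p,q)\in\Omega\times\Omega$ near which $\Phi$ is $C^2$, and let $A=D^2\Phi(p,q)$. For each $\varepsilon>0$ there are $\mathbf U,\mathbf V\in\Sym(n)$ with
\[
(D_p\Phi,\mathbf U)\in\overline J^{\,2,+}u(p),\qquad
(-D_q\Phi,\mathbf V)\in\overline J^{\,2,-}u(q),\qquad
\begin{pmatrix}\mathbf U&0\\0&-\mathbf V\end{pmatrix}\le A+\varepsilon A^2 .
\]
\end{lemma}

The second is the double ball property. For classical solutions of linear equations it was proved by Guti\'errez--Tournier \cite{GutierrezTournier} on $\mathbb H^1$ and by Tralli \cite{TralliDouble} in step two. We derive the viscosity version from the strong minimum principle \cite{Bony,BardiGoffiStrong}, whose short proof we recall. Let $\mathcal M^-(M)=\lambda\tr M^+-\Lambda\tr M^-$, so that $\mathcal M^-\le F$.

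\begin{lemma}\label{lem:double-ball}
There is $\eta=\eta(\G,\lambda,\Lambda)\in(0,1)$ with the following property. If $v\in C(B_3)$ is nonnegative, $\mathcal M^-(D_H^2v)\le\eta$ in the viscosity sense, and $v\ge1$ in $B_1$, then $v\ge\eta$ in $B_2$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v_i$ for $\eta=1/i$. Let $w$ be the lower half-relaxed limit of $\min\{v_i,1\}$. Then $w\ge0$ is lower semicontinuous, and $\mathcal M^-(D_H^2w)\le0$ in $B_3$ by \cite[Section~6]{CrandallIshiiLions}. Moreover $w=1$ in $B_1$, and the relatively closed set $\Sigma=\{w=0\}$ meets $\overline B_2$.

Suppose that a closed Euclidean ball in $B_3$ with center $z$ meets $\Sigma$ only at a boundary point $p$. We claim that the vector $e=S(p)^{\T}(p-z)$ is zero. If not, let $h=\exp(-A|\cdot-z|^2)-\exp(-A|p-z|^2)$. By \eqref{eq:hessian}, $D_H^2h(p)$ is a positive multiple of $2Aee^{\T}-S(p)^{\T}S(p)$. For large $A$, therefore, $\mathcal M^-(D_H^2h)>0$ on a small compact neighborhood $\mathcal O$ of $p$. Since $w$ is positive on the compact set $\partial\mathcal O\cap\{h\ge0\}$, we have $w-\varepsilon h>0$ on $\partial\mathcal O$ for small $\varepsilon>0$. But $w-\varepsilon h$ vanishes at $p$, so it has an interior minimum. This contradicts $\mathcal M^-(D_H^2w)\le0$.

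Thus every exterior normal to $\Sigma$ is orthogonal to $X_1,\dots,X_m$. By Bony's theorem \cite[Th\'eor\`eme~2.1]{Bony}, an integral curve of $X_i$ in $B_3$ that meets $\Sigma$ is contained in $\Sigma$. By Chow's theorem, any two points of the connected open set $B_3$ are joined by finitely many such curves. Hence $\Sigma=B_3$, which is impossible because $w=1$ in $B_1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:liouville}]
The argument has four steps.

\vspace{6pt}
\emph{Step 1: Proposition~\ref{prop:two-point} holds for viscosity solutions.}
\vspace{6pt}

The smoothness of $u$ was used only to find matrices $U,V$ satisfying \eqref{eq:sub-super} and \eqref{eq:joint}. At a positive maximum of $Z$ we have $g\ne0$, so $\Phi=L\varphi(q^{-1}p)+\beta\psi(p)$ is $C^2$ nearby. Let $\mathbf U,\mathbf V$ be given by Lemma~\ref{lem:sums}, and set
\[
U=S(p)^{\T}\mathbf US(p),\qquad V=S(q)^{\T}\mathbf VS(q).
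\]
Then \eqref{eq:sub-super} holds, since $F$, $S$ and $f$ are continuous. Evaluating the matrix inequality on $(S(p)a,S(q)b)$, for unit vectors $a,b$, gives
\[
a^{\T}Ua-b^{\T}Vb\le LQ_g(a,b)+\beta\,a^{\T}D_H^2\psi(p)\,a+C\varepsilon\|A\|^2 .
\]
We choose $\varepsilon$ so that the last term is at most $\varphi(g)^\theta$. This is \eqref{eq:joint}, with $C_2+1$ in place of $C_2$.

For $\frac9{10}\le\alpha<1$, the triple $(\alpha,3,\frac59)$ is admissible and has $\nu=\frac23>\frac59$, so case (i) applies. Take $\alpha=\frac9{10}$ and rescale by \eqref{eq:scaling}. Since $|\xi|^{9/10}+|\tau|^{5/9}\le Cd(p,q)^{9/10}$ in $B_1$, every viscosity solution in $B_R(p_0)$ satisfies
\begin{equation}\label{eq:holder}
|u(p)-u(q)|\le C_3\Bigl(\frac{d(p,q)}R\Bigr)^{9/10}\Bigl(\sup_{B_R(p_0)}|u|+R^2\sup_{B_R(p_0)}|f|\Bigr),
\qquad p,q\in B_{R/2}(p_0).
\end{equation}

\vspace{6pt}
\emph{Step 2: The Harnack inequality.}
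\vspace{6pt}

Assume first that $u\ge0$ is a solution in $B_4$ with $u(0)\le1$ and $|f|\le1$. Let $p\in B_1$ and $0<r<1$. Either $\eta\inf_{B_r(p)}u\le r^2$, or Lemma~\ref{lem:double-ball} applies to $u(p\,\delta_r\cdot)/\inf_{B_r(p)}u$. In both cases
\[
1+\inf_{B_r(p)}u\le\frac2\eta\Bigl(1+\inf_{B_{2r}(p)}u\Bigr).
\]
We iterate until the radius lies in $[1,2)$, at which point the ball contains the origin. With $n_0=\log_2(2/\eta)$, this gives
\begin{equation}\label{eq:inf-growth}
\inf_{B_r(p)}u\le Cr^{-n_0}.
\end{equation}

Let $p$ maximize $(1-d(\cdot,0))^{n_0}u$ over $\overline B_1$. We may assume that the maximum is positive, so that $R=\frac12(1-d(p,0))>0$. Then $u\le2^{n_0}u(p)$ in $B_R(p)$. For $0<s<\frac12$, \eqref{eq:holder} and \eqref{eq:inf-growth} give
\[
u(p)\le C(sR)^{-n_0}+C_3s^{9/10}\bigl(2^{n_0}u(p)+1\bigr).
\]
Fix $s$ with $C_3s^{9/10}2^{n_0}\le\frac12$. Then $R^{n_0}u(p)\le C$, and so $u\le C$ in $B_{1/2}$.

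Now let $u$ be as in Theorem~\ref{thm:main}(a). After translation and dilation by $\frac18$, the bound just proved reads
\[
u(q)\le C\bigl(u(p)+\|f\|_{L^\infty(B_1)}\bigr)\qquad\text{for }p\in B_{1/2},\quad d(p,q)<\tfrac1{16}.
\]
Any two points of $B_{1/2}$ are joined inside $B_{1/2}$ by a path of length less than $1$. A bounded number of applications along this path proves Theorem~\ref{thm:main}(a).

\vspace{6pt}
\emph{Step 3: The Liouville theorem.}
\vspace{6pt}

If an entire solution of $F(D_H^2u)=0$ is bounded below, we apply the Harnack inequality to $u-\inf_\G u$ in $B_R$ and let $R\to\infty$. This shows that $u$ is constant.

Assume instead the growth bound with $\kappa<2$. Fix $\bar\gamma\in(\frac23,1)$ with $2\bar\gamma>\kappa$. Choose $\alpha\in[\frac9{10},1)$ and $\mu\in(2,3]$ with $\bar\gamma<2\alpha/\mu$, and choose
\[
\tfrac59=\gamma_1<\gamma_2<\dots<\gamma_J=\bar\gamma,\qquad \gamma_{i+1}-\gamma_i<2-\frac4\mu .
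\]
Let $v$ solve an equation of the form \eqref{eq:main} in $B_1$, with $f=0$ and $|v|\le1$. We claim that, for $1\le i\le J$,
\begin{equation}\label{eq:bootstrap}
|v(p)-v(q)|\le C\bigl(|\xi|^\alpha+|\tau|^{\gamma_i}\bigr)\qquad\text{for }p,q\in B_{2^{-i}} .
\end{equation}
For $i=1$ this is case (i) of Proposition~\ref{prop:two-point} with the triple $(\alpha,3,\frac59)$. Suppose that it holds for some $i<J$. Then a fixed multiple of $v\circ\delta_{2^{-i}}$ satisfies hypothesis (ii) with the admissible triple $(\alpha,\mu,\gamma_{i+1})$ and with $\gamma_0=\gamma_i$. This gives \eqref{eq:bootstrap} for $i+1$.

We apply \eqref{eq:bootstrap} with $i=J$ to $v=(CR^\kappa)^{-1}u\circ\delta_R$. For fixed $x,t,t'$ and large $R$,
\[
|u(x,t)-u(x,t')|\le CR^{\kappa-2\bar\gamma}|t-t'|^{\bar\gamma}.
\]
Letting $R\to\infty$, we find that $u(x,t)=w(x)$, where $F(D^2w)=0$ in $\R^m$. If $\kappa<1+\sigma_*$, choose $\sigma$ with $\kappa<1+\sigma$ for which \eqref{eq:euclid} holds. Then the $C^\sigma$ seminorm of $Dw$ on $\{|x|<R/2\}$ is at most $CR^{\kappa-1-\sigma}$, which tends to zero. Thus $w$ is affine, and Theorem~\ref{thm:liouville} is proved.

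\vspace{6pt}
\emph{Step 4: The gradient estimate.}
\vspace{6pt}

Fix $0<\sigma<\sigma_*$. Let $\mathcal S$ be the set of all viscosity solutions in $B_1$ of equations \eqref{eq:main} with $F$ satisfying \eqref{eq:elliptic}, $|f|\le1$ and $|u|\le1$. Define
\[
\mathcal E(u,r):=\min_{\ell\text{ affine}}\ \sup_{B_r}|u-\ell|,
\qquad
\Theta(r):=\sup_{u\in\mathcal S}\ \sup_{r\le s\le1}\frac{\mathcal E(u,s)}{s^{1+\sigma}} .
\]
The function $\Theta$ is finite and nonincreasing on $(0,1]$. We claim that it is bounded.

If it is not, choose $u_i\in\mathcal S$ and $r_i\in[1/i,1]$ such that
\[
\frac{\mathcal E(u_i,r_i)}{r_i^{1+\sigma}}\ge\frac12\Theta(1/i)\ge\frac12\Theta(r_i).
\]
The left-hand side tends to infinity, so $r_i\to0$. Let $\ell_i$ attain the minimum in $\mathcal E(u_i,r_i)$, and set
\[
v_i:=\frac{(u_i-\ell_i)\circ\delta_{r_i}}{\mathcal E(u_i,r_i)} .
\]
Then
\[
\sup_{B_1}|v_i|=\mathcal E(v_i,1)=1,\qquad
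\mathcal E(v_i,R)\le2R^{1+\sigma}\quad\text{for }1\le R\le1/r_i .
\]
Best affine approximations of $v_i$ on $B_R$ and on $B_{2R}$ differ by at most $CR^{1+\sigma}$ on $B_R$. By \eqref{eq:affine}, their constant terms differ by at most $CR^{1+\sigma}$ and their slopes by at most $CR^\sigma$. Summing over dyadic radii gives
\[
\sup_{B_R}|v_i|\le CR^{1+\sigma}\qquad\text{for }1\le R\le\frac1{2r_i}.
\]

By \eqref{eq:scaling}, $F_i(D_H^2v_i)=f_i$, where $F_i$ satisfies \eqref{eq:elliptic} and $|f_i|\le r_i^2/\mathcal E(u_i,r_i)\to0$. The $F_i$ are uniformly Lipschitz, and the $v_i$ are locally equicontinuous by \eqref{eq:holder}. Along a subsequence, $F_i\to F_\infty$ and $v_i\to v$ locally uniformly. The limit is an entire viscosity solution of $F_\infty(D_H^2v)=0$ with growth of order at most $1+\sigma<1+\sigma_*$. By Theorem~\ref{thm:liouville}, $v$ is affine. This contradicts $\mathcal E(v,1)=1$ and proves the claim.

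Thus $\mathcal E(u,r)\le Cr^{1+\sigma}$ for all $u\in\mathcal S$ and $0<r\le1$. By \eqref{eq:affine}, the coefficients of the best approximations on the balls $B_{2^{-i}}$ converge geometrically. The limit $\ell$ has bounded coefficients and satisfies $|u-\ell|\le Cd(\cdot,0)^{1+\sigma}$. We apply this in $B_{1/2}(p)$ for each $p\in B_{1/2}$. We obtain $b(p)\in\R^m$ with $|b(p)|\le C$ and
\begin{equation}\label{eq:expansion}
|u(pg)-u(p)-b(p)\cdot\xi|\le Cd(g,0)^{1+\sigma}\qquad\text{for }g=(\xi,\tau)\in B_{1/2}.
\end{equation}
In particular, $\nabla_Hu(p)$ exists and equals $b(p)$.

Finally, let $p,q\in B_{1/2}$ with $0<r=d(p,q)<\frac14$, and let $a\in\R^m$ with $|a|=r$. We expand $u(q\,(a,0))-u(q)$ by \eqref{eq:expansion}, once about $q$ and once about $p$. Comparing the two expansions gives $|(b(p)-b(q))\cdot a|\le Cr^{1+\sigma}$, and hence $|b(p)-b(q)|\le Cr^\sigma$. For $r\ge\frac14$ the same bound follows from $|b|\le C$. This proves Theorem~\ref{thm:main}(b) for $u\in\mathcal S$, and the general case follows from \eqref{eq:scaling}.
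\end{proof}

\begin{remark}
Concavity and convexity of $F$ are preserved by \eqref{eq:scaling} and by limits. For such operators the Evans--Krylov theorem \cite[Theorem~6.6]{CaffarelliCabre} gives \eqref{eq:euclid} for every $\sigma<1$. If $\mathcal S$ is restricted to these operators, Steps 3 and 4 prove Theorem~\ref{thm:main}\textup{(b)} for every $\sigma<1$. This applies in particular to the Pucci and Bellman equations on any group of step two. A $C^{2,\sigma}$ estimate would require H\"older continuity of the vertical derivatives, which our argument does not give.
\end{remark}

\begin{remark}
The restriction to step two enters in Case 2 of Lemma~\ref{lem:frames}, where a single commutator has a component along any prescribed vertical direction. We do not know whether Theorem~\ref{thm:main} holds on Carnot groups of higher step.
\end{remark}

\medskip
\noindent{\bf On the use of AI.}
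This paper, including its proofs, was written by an AI system.

\end{document}
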